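\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Ext}{\operatorname{Ext}}
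\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title{The Carlson problem for matrix pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, over an arbitrary field, the possible Kronecker invariants of a block triangular matrix pencil with two prescribed diagonal blocks. The answer is deduced from a criterion for the existence of a complex of vector bundles on the projective line with prescribed terms and prescribed torsion cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Our purpose is to decide, for three matrix pencils $A'$, $A$, $A''$, whether $A$ is strictly equivalent to a pencil of the form
$$\begin{pmatrix}A'&X\\0&A''\end{pmatrix}.$$
In terms of the Kronecker quiver, this asks which triples of representations fit into a short exact sequence.

For square matrices up to similarity this is the classical Carlson problem \cite{Ca}. Its solution, due to Green and Klein \cite{Kl}, is the non-vanishing of a Littlewood--Richardson coefficient at each eigenvalue. Singular pencils have two further families of invariants, the row and the column minimal indices. They interact with each other and with all eigenvalues at once, so the problem is no longer local.

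Several special cases have been studied, mostly for their role in control theory. The first is Rosenbrock's pole assignment theorem \cite{Ro}. When one diagonal block has no rows or no columns, one obtains the row and column completion problems \cite{LMZZ}, for which we refer to Dodig and Sto\v{s}i\'c \cite{DS}. Baraga\~na and Zaballa \cite{BZ} studied the problem for restrictions and quotients of linear systems. Pencils having only minimal indices of one kind were treated by Schlesinger \cite{Sc} and by Sz\'ant\'o and Sz\"oll\H{o}si \cite{SS}. Over a finite field, a given instance can be computed by straightening in the Hall algebra \cite{BK,Sz}. To our knowledge, no necessary and sufficient conditions were available for three arbitrary pencils.

Our first main result (Theorem \ref{Thm:global}) says when there is a complex of vector bundles on $\PP$ with given terms and given torsion cohomology. One matches the line bundle summands of consecutive terms in pairs, and records the increase of the degree along each pair. The complex exists exactly when, for some matching, the resulting vector lies in a sum of permutohedral sets and an explicit monoid. When the cohomology is supported at rational points, the matching can be chosen to preserve the order, and the condition becomes a list of linear inequalities (Theorem \ref{Thm:ineq}).

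Our second main result (Theorem \ref{Thm:Carlson}) solves the Carlson problem for pencils, with no restriction on the pencils or on the field. Like the Littlewood--Richardson rule, the answer asks for the existence of a finite combinatorial object. Some search is to be expected: we show that the problem is NP-complete over $\mathbb{Q}$.

Here is the plan. Section \ref{s2} treats complexes of lattices over a discrete valuation ring. In Section \ref{s3} these are glued to complexes on $\PP$. Section \ref{s4} passes from vector bundles to coherent sheaves, and then to pencils. Section \ref{s5} contains consequences for linear systems and polynomial matrices, and the complexity statement.

\section{Weights of complexes of lattices}\label{s2}

\subsection{Basics on partitions and lattices}
We write $\N=\{0,1,2,\ldots\}$ and $[n]=\{1,\ldots,n\}$. For a finite set $X$, let $(\eps_a)_{a\in X}$ be the standard basis of $\Z^X$. For $w\in\Z^X$ and $S\subseteq X$ we put $w(S)=\sum_{a\in S}w_a$ and $|w|=w(X)$. For a partition $\nu$ we put
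\begin{equation}\label{Eq:columns}
\nu_{[m]}:=\nu_1+\cdots+\nu_m=\sum_h\min(m,h),
\end{equation}
where $h$ runs over the column lengths of $\nu$, and
$$\Pi_X(\nu):=\{w\in\N^X\mid |w|=|\nu|\text{ and }w(S)\leq\nu_{[\#S]}\text{ for all }S\subseteq X\}.$$
This set is empty when $\nu$ has more than $\#X$ non-zero parts.

Let $R$ be a discrete valuation ring with uniformizer $\pi$ and fraction field $F$. An $R$-module has \emph{type} $\lambda$ if it is isomorphic to $\bigoplus_iR/\pi^{\lambda_i}R$. Let $c^\lambda_{\mu^1,\ldots,\mu^r}$ be the coefficient of the Schur function $s_\lambda$ in $s_{\mu^1}\cdots s_{\mu^r}$.

\begin{theorem}[\cite{Kl}, see also \cite{Fu}]\label{Thm:Klein}
A module of type $\lambda$ has a filtration with successive quotients of types $\mu^1,\ldots,\mu^r$ if and only if $c^\lambda_{\mu^1,\ldots,\mu^r}\neq0$.
\end{theorem}

For partitions with one row the coefficient is a Kostka number, whose non-vanishing is governed by the dominance order. Hence a module of type $\nu$ has a filtration with cyclic quotients of lengths $w_1,\ldots,w_r$ if and only if $w\in\Pi_{[r]}(\nu)$.

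Let $V$ be an $F$-vector space with a finite basis $(f_a)_{a\in X}$. A \emph{lattice} is a finitely generated $R$-submodule spanning $V$. Given a total order $o$ on $X$, let $V_{\leq a}$ and $V_{<a}$ be the spans of the $f_b$ with $b\leq_oa$ and with $b<_oa$, respectively. For a lattice $L$, the coefficients of $f_a$ in the vectors of $L\cap V_{\leq a}$ form a fractional ideal $\pi^{-\delta_a}R$. This defines
$$\delta^o(L):=(\delta_a)_{a\in X}\in\Z^X.$$
An automorphism of $V$ is \emph{$o$-triangular} if it preserves every $V_{\leq a}$. Such an automorphism changes $\delta^o(L)$ by subtracting the valuations of its diagonal entries. Every lattice has a triangular basis, so the $o$-triangular automorphisms act transitively on lattices.

\subsection{Linkages and weights}
Fix $n_0,\ldots,n_N\in\N$. A \emph{linkage} is a finite set $\Sigma=\Sigma_1\sqcup\cdots\sqcup\Sigma_N$ with maps
$$s:\Sigma_k\to[n_{k-1}],\qquad t:\Sigma_k\to[n_k],$$
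such that $t$ and $s$ together give a bijection $\Sigma_k\sqcup\Sigma_{k+1}\to[n_k]$ for $0\leq k\leq N$. Here $\Sigma_0=\Sigma_{N+1}=\emptyset$. The elements of $\Sigma_k$ are the \emph{strands of level $k$}. A pair of strands $(\sigma,\tau)$ is called
\begin{enumerate}
\item \emph{interlocked}, if $\sigma\in\Sigma_k$, $\tau\in\Sigma_{k+1}$ and $s(\tau)<t(\sigma)$;
\item \emph{crossing}, if $\sigma,\tau\in\Sigma_k$, $s(\sigma)<s(\tau)$ and $t(\sigma)>t(\tau)$.
\end{enumerate}
Let $C_\Sigma\subseteq\Z^\Sigma$ be the additive monoid generated by the vectors
$$\eps_\sigma+\eps_\tau\quad\text{for $(\sigma,\tau)$ interlocked},\qquad
\eps_\sigma-\eps_\tau\quad\text{for $(\sigma,\tau)$ crossing}.$$

A linkage defines an exact complex $V_\Sigma^\bullet$ of $F$-vector spaces. The space $V^k_\Sigma$ has a basis $f_1^k,\ldots,f_{n_k}^k$, and for $\sigma\in\Sigma_k$,
$$d\big(f^{k-1}_{s(\sigma)}\big)=f^k_{t(\sigma)},\qquad d\big(f^k_{t(\sigma)}\big)=0.$$
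A \emph{complex of lattices} in $V_\Sigma^\bullet$ consists of lattices $L^k\subseteq V_\Sigma^k$ with $dL^{k-1}\subseteq L^k$. We write $\delta(L^k)$ for the vector attached to the natural order on $[n_k]$. The \emph{weight} $\wt(L^\bullet)\in\Z^\Sigma$ is defined by
$$\wt(L^\bullet)_\sigma:=\delta(L^k)_{t(\sigma)}-\delta(L^{k-1})_{s(\sigma)}\qquad(\sigma\in\Sigma_k).$$

\begin{theorem}\label{Thm:local}
Let $\nu^1,\ldots,\nu^N$ be partitions. The weights of the complexes of lattices $L^\bullet\subseteq V_\Sigma^\bullet$ such that $H^k(L^\bullet)$ has type $\nu^k$ for $1\leq k\leq N$ form the set
$$\Pi_{\Sigma_1}(\nu^1)+\cdots+\Pi_{\Sigma_N}(\nu^N)+C_\Sigma.$$
\end{theorem}

The proof takes up the next two subsections.

\subsection{Two preparatory lemmas}
Let $o,o'$ be total orders on $X$. An \emph{inversion} is a pair $(a,b)$ with $a<_ob$ and $b<_{o'}a$. Let $M(o,o')$ be the monoid generated by the vectors $\eps_a-\eps_b$ for all inversions. The following lemma is familiar from the study of semi-infinite orbits in the affine Grassmannian, see \cite{Ka}. We give a proof that works for any residue field.

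\begin{lemma}\label{Lem:order}
Let $L$ be a lattice in $V$.
\begin{enumerate}
\item We have $\delta^{o'}(L)-\delta^o(L)\in M(o,o')$.
\item For every $m\in M(o,o')$ there is a product $g$ of transvections $f_b\mapsto f_b+cf_a$, with $(a,b)$ an inversion and $c\in F$, such that
$$\delta^o(gL)=\delta^o(L),\qquad\delta^{o'}(gL)=\delta^o(L)+m.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $o'$ arises from $o$ by exchanging two neighbours $a<_ob$. Write $\delta=\delta^o(L)$ and $\delta'=\delta^{o'}(L)$. These vectors agree outside $a$ and $b$. Their entries at $a$ and $b$ can be computed from the lattice induced in the plane $V_{\leq b}/V_{<a}$, which has a basis
$$\pi^{-\delta_a}f_a,\qquad\pi^{-\delta_b}(f_b+\gamma f_a)$$
with $\gamma\in F$. Reading off the coefficients of $f_a$, and then taking the determinant, gives
$$\delta'_a=\max(\delta_a,\delta_b-\val\gamma),\qquad\delta'_a+\delta'_b=\delta_a+\delta_b.$$
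Thus $\delta'=\delta+y(\eps_a-\eps_b)$ with $y\in\N$. The transvection $f_b\mapsto f_b+cf_a$ keeps $\delta$ and replaces $\gamma$ by $\gamma+c$, so it can give $y$ any value in $\N$.

In general, choose orders $o=o_0,o_1,\ldots,o_\ell=o'$ such that each step exchanges two neighbours and each inversion is exchanged exactly once. Summing over the steps proves (1). For (2), write $m$ as an $\N$-linear combination of the generators, and adjust the steps $1,2,\ldots,\ell$ in turn. The transvection used at step $r$ is unitriangular for $o_0,\ldots,o_{r-1}$. It therefore changes neither $\delta^o$ nor the steps already adjusted.
\end{proof}

\begin{lemma}\label{Lem:Pieri}
Fix an order $o$, a lattice $B$ and a partition $\nu$. As $Z$ runs over the lattices containing $B$ with $Z/B$ of type $\nu$, the vector $\delta^o(Z)-\delta^o(B)$ runs over $\Pi_X(\nu)$.
\end{lemma}

\begin{proof}
The images of the modules $Z\cap V_{\leq a}$ filter $Z/B$ with cyclic quotients of lengths $\delta^o(Z)_a-\delta^o(B)_a$. By Theorem \ref{Thm:Klein}, the vector of these lengths lies in $\Pi_X(\nu)$.

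Conversely, let $w\in\Pi_X(\nu)$. Filter a module $H$ of type $\nu$ with cyclic quotients of lengths $w_a$, taken in the order $o$. Lift a generator of the quotient indexed by $a$ to an element $h_a\in H$. Put $Z'=\bigoplus_aRf_a$, and let $B'$ be the kernel of the surjection $Z'\to H$, $f_a\mapsto h_a$. Then $\delta^o(Z')-\delta^o(B')=w$. Choose an $o$-triangular $g$ with $gB'=B$, and take $Z=gZ'$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:local}}
Let $U^k\subseteq V^k_\Sigma$ be the kernel of $d$. It has the basis $(f^k_{t(\sigma)})_{\sigma\in\Sigma_k}$. The maps $s$ and $t$ induce two orders on $\Sigma_k$, which we denote by the same letters. Let $\star$ be the order on $[n_k]$ which lists first $t(\Sigma_k)$ and then $s(\Sigma_{k+1})$, both increasingly. For a lattice $L\subseteq V_\Sigma^k$, and for $\sigma\in\Sigma_k$ and $\tau\in\Sigma_{k+1}$, the definitions give
$$\delta^\star(L)_{t(\sigma)}=\delta^t(L\cap U^k)_\sigma,\qquad
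\delta^\star(L)_{s(\tau)}=\delta^s(dL)_\tau.$$
The inversions from $\star$ to the natural order are the pairs $(t(\sigma),s(\tau))$ with $(\sigma,\tau)$ interlocked.

Let $L^\bullet$ be a complex of lattices, and put $Z^k=L^k\cap U^k$ and $B^k=dL^{k-1}$. By Lemma \ref{Lem:order}(1),
\begin{equation}\label{Eq:star}
\delta(L^k)=\delta^\star(L^k)+\sum y_{\sigma\tau}\big(\eps_{t(\sigma)}-\eps_{s(\tau)}\big),\qquad y_{\sigma\tau}\in\N,
\end{equation}
where the sum is over the interlocked pairs with $\sigma\in\Sigma_k$. Substituting this in the definition of the weight, we obtain
\begin{equation}\label{Eq:weight}
\wt(L^\bullet)=\sum_k\big(\delta^t(Z^k)-\delta^t(B^k)\big)+\sum_k\big(\delta^t(B^k)-\delta^s(B^k)\big)+\sum y_{\sigma\tau}(\eps_\sigma+\eps_\tau).
\end{equation}
The terms of the first sum lie in $\Pi_{\Sigma_k}(\nu^k)$ by Lemma \ref{Lem:Pieri}. The inversions from $s$ to $t$ are the crossing pairs, so the second sum lies in $C_\Sigma$ by Lemma \ref{Lem:order}(1). The third sum lies in $C_\Sigma$ as well.

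For the converse, we show that the three sums can be prescribed independently. By Lemma \ref{Lem:order}(2), there are lattices $B^k\subseteq U^k$ realizing any given $\N$-linear combination of the vectors $\eps_\sigma-\eps_\tau$ attached to crossing pairs. By Lemma \ref{Lem:Pieri}, there are then lattices $Z^k\supseteq B^k$ in $U^k$, with quotient of type $\nu^k$, realizing any given elements of $\Pi_{\Sigma_k}(\nu^k)$.

Let $L_0^k$ be the direct sum of $Z^k$ and the preimage of $B^{k+1}$ in the span of the $f^k_{s(\tau)}$, where $Z^0=B^{N+1}=0$. Apply Lemma \ref{Lem:order}(2) to the order $\star$ and the natural order. It gives $L^k=gL_0^k$ satisfying \eqref{Eq:star} for any given numbers $y_{\sigma\tau}\in\N$. Here $g$ is a product of transvections $f^k_{s(\tau)}\mapsto f^k_{s(\tau)}+cf^k_{t(\sigma)}$. It fixes $U^k$ pointwise and satisfies $d\circ g=d$. Hence $L^k\cap U^k=Z^k$ and $dL^k=B^{k+1}$. So $L^\bullet$ is a complex of lattices with the required cohomology, and \eqref{Eq:weight} shows that it has the required weight. \qed

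\section{Complexes of vector bundles on the projective line}\label{s3}

\subsection{Basics on coherent sheaves}
Let $\K$ be a field, $\PP$ the projective line over $\K$, and $F$ its function field. The letter $p$ denotes a closed point of $\PP$, and $\deg p$ its degree over $\K$.

Every vector bundle is isomorphic to $\cO(e):=\bigoplus_i\cO(e_i)$ for a unique weakly decreasing sequence of integers $e$, its \emph{type}. Every coherent sheaf is the direct sum of a vector bundle and a torsion sheaf. The \emph{type} of a torsion sheaf is the family $\nu=(\nu(p))_p$ of the types of its stalks. All families of partitions below are understood to vanish at almost every point.

Let $V$ be an $F$-vector space with basis $f_1,\ldots,f_n$. A vector bundle $\cE$ with generic fibre $V$ is the same as a family of $\cO_p$-lattices $\cE_p\subseteq V$, almost all spanned by the basis. The subbundles $\cE\cap V_{\leq m}$ form a filtration of $\cE$. Its $m$-th quotient is a line bundle of degree
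\begin{equation}\label{Eq:degree}
\sum_p\deg p\cdot\delta(\cE_p)_m.
\end{equation}

\subsection{Complexes with prescribed cohomology}
Let $e^0,\ldots,e^N$ be weakly decreasing sequences of integers, of lengths $n_0,\ldots,n_N$. Let $\nu^1,\ldots,\nu^N$ be families of partitions. For a linkage $\Sigma$ we define $x=x^\Sigma\in\Z^\Sigma$ by
$$x_\sigma:=e^k_{t(\sigma)}-e^{k-1}_{s(\sigma)}\qquad(\sigma\in\Sigma_k).$$
We call $(e^\bullet,\nu^\bullet)$ \emph{admissible} if there is a linkage $\Sigma$ such that
\begin{equation}\label{Eq:admissible}
x^\Sigma=\sum_{k,p}\deg p\cdot w^{k,p}+z\qquad\text{for some }w^{k,p}\in\Pi_{\Sigma_k}(\nu^k(p))\text{ and }z\in C_\Sigma.
\end{equation}

\begin{theorem}\label{Thm:global}
There is a complex $\cO(e^0)\to\cdots\to\cO(e^N)$ with $H^0=0$, and with $H^k$ a torsion sheaf of type $\nu^k$ for $1\leq k\leq N$, if and only if $(e^\bullet,\nu^\bullet)$ is admissible.
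\end{theorem}

We need the normal form of filtered complexes due to Barannikov \cite{Ba}.

\begin{lemma}\label{Lem:normal}
Let $0\to V^0\to\cdots\to V^N\to0$ be an exact complex of finite-dimensional vector spaces, each with a complete flag $(V^k_{\leq m})_m$. For some linkage $\Sigma$, there is an isomorphism with $V_\Sigma^\bullet$ taking these flags to the standard ones.
\end{lemma}

\begin{proof}
The space $U^k=\ker d=dV^{k-1}$ has two filtrations, by $U^k\cap V^k_{\leq m}$ and by $dV^{k-1}_{\leq m}$. Choose a basis $(u_\sigma)_{\sigma\in\Sigma_k}$ adapted to both. Let $t(\sigma)$ and $s(\sigma)$ be the indices at which $u_\sigma$ enters the first and the second filtration. At each $m\in[n_k]$, exactly one of $\dim(U^k\cap V^k_{\leq m})$ and $\dim dV^k_{\leq m}$ increases, and it does so by one. Hence $\Sigma$ is a linkage. Put $f^k_{t(\sigma)}=u_\sigma$, and let $f^{k-1}_{s(\sigma)}$ be a preimage of $u_\sigma$ in $V^{k-1}_{\leq s(\sigma)}$. These vectors form the required bases.
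\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:global}]
Let $\cE^\bullet$ be such a complex. Its generic fibre is exact, and the sums of the first $m$ summands of $\cO(e^k)$ define complete flags in it. By Lemma \ref{Lem:normal} we may identify the generic fibre with some $V^\bullet_\Sigma$. Then \eqref{Eq:degree} gives
$$x^\Sigma=\sum_p\deg p\cdot\wt(\cE_p^\bullet),$$
and \eqref{Eq:admissible} follows from Theorem \ref{Thm:local}.

Conversely, assume \eqref{Eq:admissible} and fix a rational point $\infty$. By Theorem \ref{Thm:local}, at each $p$ there is a complex of lattices $L^\bullet_p\subseteq V_\Sigma^\bullet$ with cohomology of types $\nu^k(p)$, and with weight
$$\sum_kw^{k,p}\quad\text{if }p\neq\infty,\qquad z+\sum_kw^{k,\infty}\quad\text{if }p=\infty.$$
At the points $p\neq\infty$ where all $\nu^k(p)$ vanish, we take the lattices spanned by the bases. This gives a complex $\cE^\bullet$ of vector bundles with the required cohomology.

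Let $\bar e^k_m$ be the degree \eqref{Eq:degree} of the $m$-th quotient of $\cE^k$. By construction,
$$\bar e^k_{t(\sigma)}-\bar e^{k-1}_{s(\sigma)}=x_\sigma=e^k_{t(\sigma)}-e^{k-1}_{s(\sigma)}\qquad(\sigma\in\Sigma_k).$$
Multiplying the two basis vectors at the ends of a strand by the same power of a uniformizer at $\infty$ is an automorphism of $V^\bullet_\Sigma$. Applied to $L^\bullet_\infty$, it preserves the cohomology and adds any chosen integer to both $\bar e^k_{t(\sigma)}$ and $\bar e^{k-1}_{s(\sigma)}$. We may therefore arrange that $\bar e^k=e^k$ for all $k$.

Now $\cE^k$ has a filtration with successive quotients $\cO(e^k_1),\cO(e^k_2),\ldots$, the first being a subbundle. Since $e^k$ is weakly decreasing, $\Ext^1(\cO(e^k_m),\cO(e^k_l))=0$ for $l<m$. The filtration splits, and $\cE^k\cong\cO(e^k)$.
\end{proof}

\subsection{Inequalities: rational support}
A set of strands is \emph{independent} if it contains no interlocked pair. The hypothesis of the next theorem always holds when $\K$ is algebraically closed.

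\begin{theorem}\label{Thm:ineq}
Suppose that all $\nu^k(p)$ vanish when $\deg p>1$, and put $q^k:=\sum_p\nu^k(p)$. Then $(e^\bullet,\nu^\bullet)$ is admissible if and only if there is a linkage $\Sigma$ without crossing pairs such that $x=x^\Sigma$ is non-negative and
\begin{equation}\label{Eq:ineq}
x(S)-\sum_kq^k_{[\#(S\cap\Sigma_k)]}\leq\frac12\Big(|x|-\sum_k|q^k|\Big)
\end{equation}
for every independent set $S\subseteq\Sigma$.
\end{theorem}

Part (3) of the following lemma is the necessity of Schlesinger's conditions \cite{Sc}. For part (2), compare \cite{BZ}.

\begin{lemma}\label{Lem:types}
Let $\beta$, $\zeta$, $e$ be weakly decreasing sequences of integers.
\begin{enumerate}
\item If $\cO(\beta)$ is a subsheaf of $\cO(\zeta)$ of the same rank, then $\beta_l\leq\zeta_l$ for all $l$.
\item If moreover the quotient has type $\nu$ and is supported at rational points, then $\zeta-\beta\in\Pi_{[\rho]}(\sum_p\nu(p))$, where $\rho$ is the rank.
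\item If $0\to\cO(\zeta)\to\cO(e)\to\cO(\beta)\to0$ is exact and $e$ has length $n$, there is a splitting $[n]=\{i_1<i_2<\cdots\}\sqcup\{j_1<j_2<\cdots\}$, into sets whose sizes are the lengths of $\zeta$ and $\beta$, such that $\zeta_l\leq e_{i_l}$, $\beta_l\geq e_{j_l}$, and
$$e_1+\cdots+e_m\leq\sum_{i_l\leq m}\zeta_l+\sum_{j_l\leq m}\beta_l$$
for all $m$, with equality for $m=n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\beta_l>\zeta_l$, the first $l$ summands of $\cO(\beta)$ map into the first $l-1$ summands of $\cO(\zeta)$. This contradicts injectivity.

(2) Filter each stalk of the quotient by the powers of the maximal ideal. This gives a chain of bundles from $\cO(\beta)$ to $\cO(\zeta)$, with one step $\cG\subset\cG'\subseteq\cG(p)$ for each column of each $\nu(p)$. The length of $\cG'/\cG$ is the length $h$ of that column. By (1), the types of $\cG'$ and $\cG$ differ by a vector with $h$ entries equal to $1$ and all others equal to $0$. The columns of $\sum_p\nu(p)$ are those of all the $\nu(p)$ together, so \eqref{Eq:columns} gives the claim.

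(3) Let $\cE_m$ be the sum of the first $m$ summands of $\cO(e)$. Let $\cZ_m$ be its intersection with $\cO(\zeta)$, and $\cB_m$ its image in $\cO(\beta)$. Take for the $i_l$ and the $j_l$ the indices at which the ranks of $\cZ_m$ and of $\cB_m$ increase. If $\zeta_l>e_{i_l}$, the first $l$ summands of $\cO(\zeta)$ lie in $\cZ_{i_l-1}$, which has rank $l-1$. If $\beta_l<e_{j_l}$, the sheaf $\cB_{j_l}$ of rank $l$ lies in the first $l-1$ summands of $\cO(\beta)$. Both are impossible.

Finally, $\deg\cE_m=\deg\cZ_m+\deg\cB_m$. Taking exterior powers shows that the degree of a subsheaf of rank $r$ is at most the sum of the first $r$ entries of the type. This gives the last inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:ineq}]
Suppose that $(e^\bullet,\nu^\bullet)$ is admissible, and take a complex as in Theorem \ref{Thm:global}. Let $\cB^k\subseteq\cZ^k\subseteq\cO(e^k)$ be its boundaries and cycles. They are bundles of the same rank, of types $\beta^k$ and $\zeta^k$. Apply Lemma \ref{Lem:types}(3) to
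$$0\to\cZ^k\to\cO(e^k)\to\cB^{k+1}\to0$$
to get indices $i^k_l$ and $j^k_l$. Let the $l$-th strand $\sigma$ of level $k$ have $s(\sigma)=j^{k-1}_l$ and $t(\sigma)=i^k_l$. This is a linkage without crossing pairs. We have $x=u+w+v$, where
$$u_\sigma=\beta^k_l-e^{k-1}_{s(\sigma)},\qquad w_\sigma=\zeta^k_l-\beta^k_l,\qquad v_\sigma=e^k_{t(\sigma)}-\zeta^k_l.$$
By Lemma \ref{Lem:types}, these three vectors are non-negative, the restriction of $w$ to $\Sigma_k$ lies in $\Pi_{\Sigma_k}(q^k)$, and
\begin{equation}\label{Eq:prefix}
v(\{\sigma\in\Sigma_k\mid t(\sigma)\leq m\})\leq u(\{\tau\in\Sigma_{k+1}\mid s(\tau)\leq m\}),
\end{equation}
with equality for $m=n_k$. In particular $|u|=|v|$, so the right hand side of \eqref{Eq:ineq} equals $|u|$.

Let $S$ be independent. Fix $k$, and let $m$ be the largest element of $\{0\}\cup t(S\cap\Sigma_k)$. Every $\tau\in S\cap\Sigma_{k+1}$ has $s(\tau)>m$. So \eqref{Eq:prefix} gives
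$$v(S\cap\Sigma_k)+u(S\cap\Sigma_{k+1})\leq u(\Sigma_{k+1}).$$
Summing over $0\leq k\leq N$, we get $v(S)+u(S)\leq|u|$. Together with the bound on $w(S\cap\Sigma_k)$, this proves \eqref{Eq:ineq}.

For the converse we use the max-flow min-cut theorem \cite{FF} in the following form. Consider a bipartite graph with parts $P$ and $Q$, edge capacities in $\N\cup\{\infty\}$, and $b\in\N^{P\sqcup Q}$ with $b(P)=b(Q)$. Suppose that
\begin{equation}\label{Eq:cut}
b(Y)-\operatorname{cap}(Y)\leq b(P)
\end{equation}
for every set of vertices $Y$, where $\operatorname{cap}(Y)$ is the total capacity of the edges with both ends in $Y$. Then the edges can be labelled by non-negative integers, bounded by the capacities, so that the labels at each vertex $a$ add up to $b_a$.

Our graph has one vertex for each strand $\sigma$, with $b_\sigma=x_\sigma$. It also has one vertex for each column of each $\nu^k(p)$, on which $b$ is the length of the column. Interlocked strands are joined by an edge of infinite capacity. A column of $\nu^k(p)$ is joined to each strand of level $k$ by an edge of capacity $1$. The part $P$ consists of the strands of even level and the columns with $k$ odd.

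Add the inequalities \eqref{Eq:ineq} for the set of all strands of even level and for the set of all strands of odd level. The result is $\sum_k|q^k|\leq\sum_kq^k_{[\#\Sigma_k]}$. Hence $q^k_{[\#\Sigma_k]}=|q^k|$ for all $k$, and both inequalities are equalities. This means that
$$b(P)=b(Q)=\frac12\Big(|x|+\sum_k|q^k|\Big).$$
To check \eqref{Eq:cut}, we may assume that the set $S$ of strands in $Y$ is independent. A column of $\nu^k(p)$ of length $h$ contributes at most $h-\min(h,\#(S\cap\Sigma_k))$ to the left hand side. By \eqref{Eq:columns} and \eqref{Eq:ineq},
$$b(Y)-\operatorname{cap}(Y)\leq x(S)+\sum_k\Big(|q^k|-q^k_{[\#(S\cap\Sigma_k)]}\Big)\leq b(P).$$
So a labelling exists. The labels on the edges at a column of length $h$ form a vector in $\{0,1\}^{\Sigma_k}$ with $h$ ones. By \eqref{Eq:columns}, the sum $w^{k,p}$ of these vectors over the columns of $\nu^k(p)$ lies in $\Pi_{\Sigma_k}(\nu^k(p))$. The remaining labels express $x-\sum w^{k,p}$ as an element of $C_\Sigma$. This is \eqref{Eq:admissible}.
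\end{proof}

\section{Exact sequences and matrix pencils}\label{s4}

For the Kronecker canonical form we refer to \cite[Chapter XII]{Ga}.

\subsection{Exact sequences of coherent sheaves}
For $0\leq k\leq N$, let $\cF^k=\cO(e^k)\oplus\cT^k$, where $\cT^k$ is a torsion sheaf of type $\lambda^k$.

\begin{proposition}\label{Prop:exact}
There is an exact sequence $0\to\cF^0\to\cdots\to\cF^N\to0$ if and only if there are families of partitions $\alpha^0,\ldots,\alpha^{N+1}$ and $\nu^{-1},\ldots,\nu^N$ such that
\begin{enumerate}
\item $\alpha^0$, $\alpha^{N+1}$, $\nu^{-1}$, $\nu^0$ and $\nu^N$ vanish;
\item $c^{\lambda^k(p)}_{\alpha^k(p),\,\nu^{k-1}(p),\,\alpha^{k+1}(p)}\neq0$ for all $p$ and $0\leq k\leq N$;
\item $(e^\bullet,\nu^\bullet)$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
In an exact sequence, the torsion subsheaves form a subcomplex $\cT^\bullet$. The quotient complex $\cE^\bullet$ has terms $\cO(e^k)$, and
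\begin{equation}\label{Eq:shift}
H^k(\cE^\bullet)\cong H^{k+1}(\cT^\bullet)\qquad\text{for all }k.
\end{equation}
Let $\nu^k$ be the type of this torsion sheaf, and $\alpha^k$ the type of the image of $\cT^{k-1}$ in $\cT^k$. Then (1) holds; for $\nu^0$, note that $H^0(\cE^\bullet)$ is also torsion-free. Conditions (2) and (3) follow from Theorems \ref{Thm:Klein} and \ref{Thm:global}.

Conversely, by (2) each $\cT^k$ has a filtration with quotients of types $\alpha^k$, $\nu^{k-1}$, $\alpha^{k+1}$. Identifying the top quotient of $\cT^k$ with the bottom subsheaf of $\cT^{k+1}$ gives a complex $\cT^\bullet$. By (1), (3) and Theorem \ref{Thm:global}, there is a complex $\cE^\bullet$ with terms $\cO(e^k)$ satisfying \eqref{Eq:shift}.

We lift the isomorphisms \eqref{Eq:shift} to maps $\phi:\cE^k\to\cT^{k+1}$ with $d\phi=\phi d$. Since the targets are torsion sheaves, this can be done on each stalk separately. Write $\cE^k_p=Z^k\oplus W^k$, where $Z^k$ is the module of cycles; both summands are free. Define $\phi$ on $Z^k$ by lifting the map $Z^k\to H^{k+1}(\cT^\bullet_p)$ to the cycles of $\cT^{k+1}_p$. Then $\phi d$ sends $W^k$ into the boundaries of $\cT_p^{k+2}$, and we define $\phi$ on $W^k$ by lifting this map through $d$.

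The differential $(u,v)\mapsto(du,\phi u-dv)$ makes the sheaves $\cE^k\oplus\cT^k$ into a complex. Its connecting maps are the isomorphisms \eqref{Eq:shift}, so it is exact.
\end{proof}

\subsection{Pencils as complexes}
Let $\xi,\eta$ be homogeneous coordinates on $\PP$. A \emph{pencil} is a matrix $A=\xi A_0+\eta A_1$, where $A_0,A_1$ are $m\times n$ matrices over $\K$; we allow $m=0$ or $n=0$. Pencils $A$ and $GAH$, with $G,H$ constant and invertible, are \emph{strictly equivalent}. Equivalence classes of pencils are the isomorphism classes of representations of the Kronecker quiver.

We view $A$ as a map $\cO(-1)^n\to\cO^m$. The Kronecker form shows that
$$\ker A\cong\bigoplus_i\cO(-1-c_i),\qquad\coker A\cong\bigoplus_j\cO(r_j)\oplus\cT_A,$$
where the $c_i$ and the $r_j$ are the column and the row minimal indices. The type $\lambda_A$ of the torsion sheaf $\cT_A$ lists the exponents of the homogeneous elementary divisors. The points in its support are the \emph{eigenvalues} of $A$. We write $\kappa(A)$ for the sequence $(-1-c_i)_i$ and $r(A)$ for the sequence $(r_j)_j$, both in weakly decreasing order. The Kronecker invariants $\kappa(A)$, $r(A)$, $\lambda_A$ determine $A$ up to strict equivalence.

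We say that $A$ is an \emph{extension of $A''$ by $A'$} if it is strictly equivalent to $\left(\begin{smallmatrix}A'&X\\0&A''\end{smallmatrix}\right)$ for some pencil $X$.

\begin{lemma}\label{Lem:snake}
The pencil $A$ is an extension of $A''$ by $A'$ if and only if there is an exact sequence of sheaves
$$0\to\ker A'\to\ker A\to\ker A''\to\coker A'\to\coker A\to\coker A''\to0.$$
\end{lemma}

\begin{proof}
Necessity is the snake lemma. For sufficiency, denote the six sheaves by $\cK'$, $\cK$, $\cK''$, $\cC'$, $\cC$, $\cC''$, and the middle map by $\partial$. Since $\Ext^2$ vanishes on $\PP$, the maps
$$\Ext^1(\cK'',\cK')\to\Ext^1(\ker\partial,\cK'),\qquad\Ext^1(\cC'',\cC')\to\Ext^1(\cC'',\coker\partial)$$
are surjective. Lift the classes of $\cK$ and $\cC$ to extensions
$$0\to\cK'\to\widetilde{\cK}\to\cK''\to0,\qquad0\to\cC'\to\widetilde{\cC}\to\cC''\to0.$$
The composite $\widetilde{\cK}\to\cK''\xrightarrow{\partial}\cC'\to\widetilde{\cC}$ is a two-term complex with kernel $\cK$ and cokernel $\cC$. It has the subcomplex $\cK'\xrightarrow{0}\cC'$, with quotient $\cK''\xrightarrow{0}\cC''$.

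An object of the bounded derived category of $\PP$ is isomorphic to the sum of its shifted cohomology sheaves. Hence we obtain a distinguished triangle $A'\to A\to A''\to A'[1]$, where pencils are regarded as complexes in degrees $-1$ and $0$. By Beilinson's theorem \cite{Be}, this way of regarding pencils extends to an equivalence between the bounded derived categories of the Kronecker quiver and of $\PP$. The triangle therefore comes from a short exact sequence of representations. Bases adapted to the subrepresentation give the block triangular form.
\end{proof}

\subsection{Solution of the Carlson problem}
Given three pencils $A'$, $A$, $A''$, we put
$$(e^0,\ldots,e^5):=\big(\kappa(A'),\ \kappa(A),\ \kappa(A''),\ r(A'),\ r(A),\ r(A'')\big).$$

\begin{theorem}\label{Thm:Carlson}
Over any field $\K$, the pencil $A$ is an extension of $A''$ by $A'$ if and only if there are families of partitions $\nu^2,\nu^3,\nu^4$ with the following properties.
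\begin{enumerate}
\item At every closed point $p$,
$$\sum_{\alpha,\beta}c^{\lambda_{A'}(p)}_{\nu^2(p),\,\alpha}\;c^{\lambda_A(p)}_{\alpha,\,\nu^3(p),\,\beta}\;c^{\lambda_{A''}(p)}_{\beta,\,\nu^4(p)}\neq0.$$
\item With $\nu^1=\nu^5=0$, some linkage satisfies \eqref{Eq:admissible}.
\end{enumerate}
If all eigenvalues of the three pencils are rational over $\K$, then (2) may be replaced by:
\begin{enumerate}
\item[(2$'$)] With $\nu^1=\nu^5=0$, some linkage $\Sigma$ without crossing pairs satisfies $x^\Sigma\geq0$ and the inequalities \eqref{Eq:ineq}.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Proposition \ref{Prop:exact} to the six sheaves in Lemma \ref{Lem:snake}. The first three are vector bundles, which forces $\alpha^1$, $\alpha^2$, $\alpha^3$ and $\nu^1$ to vanish. What remains of the conditions of the proposition is (1) and (2), with $\alpha=\alpha^4(p)$ and $\beta=\alpha^5(p)$. By (1), the families $\nu^k$ are supported at eigenvalues. So the last assertion follows from Theorem \ref{Thm:ineq}.
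\end{proof}

\begin{remark}
When the eigenvalues are rational, the criterion involves only the minimal indices and the partitions attached to the eigenvalues. In particular the answer does not change under extension of the field, even if $\K$ is finite. For finite $\K$, Theorem \ref{Thm:Carlson} says exactly which Hall numbers of the Kronecker quiver are non-zero.
\end{remark}

\subsection{Examples}
If the three pencils are regular, there are no strands. Admissibility forces all $\nu^k$ to vanish, and we recover the conditions $c^{\lambda_A(p)}_{\lambda_{A'}(p),\lambda_{A''}(p)}\neq0$ of Green and Klein.

Next let $A'$ be the $m\times0$ pencil, let $A''$ be regular with rational eigenvalues, and let $A$ have $m$ row minimal indices and no other invariants. Then $\nu^2=\nu^3=0$ and $\nu^4=\lambda_{A''}$. The linkage without crossing pairs has $m$ strands, all of level $4$, with $x=r(A)$ and $C_\Sigma=0$. The criterion says that $r(A)$ is dominated by $\sum_p\lambda_{A''}(p)$. This is Rosenbrock's condition.

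Crossing pairs are needed in general. Let $\K=\mathbb{R}$, and let $A''$ be a $2\times2$ pencil with determinant $\xi^2+\eta^2$. Let $A'$ and $A$ have only row minimal indices, equal to $(a,0)$ and $(a+1,1)$. The sum in \eqref{Eq:admissible} is $(2,0)$ or $(0,2)$. The linkage without crossing has $x=(1,1)$ and $C_\Sigma=0$, so it fails. The other linkage has $x=(1-a,1+a)$ and $C_\Sigma=\N\cdot(1,-1)$. Thus a real extension exists exactly when $a\leq1$, while a complex one exists for every $a$.

\section{Linear systems, polynomial matrices and complexity}\label{s5}

\subsection{Pencils without column minimal indices}
Up to transposition, these include the pencils of linear systems considered in \cite{BZ}. Put $a=r(A')$, $e=r(A)$ and $b=r(A'')$, and let $n$ be the length of $e$.

\begin{corollary}
Suppose that $A'$, $A$, $A''$ have rational eigenvalues and no column minimal indices. Then $A$ is an extension of $A''$ by $A'$ if and only if there are a family of partitions $\nu$ and a splitting $[n]=\{i_1<i_2<\cdots\}\sqcup\{j_1<j_2<\cdots\}$, into sets whose sizes are the lengths of $a$ and $b$, such that for $q=\sum_p\nu(p)$:
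\begin{enumerate}
\item $\sum_\beta c^{\lambda_A(p)}_{\lambda_{A'}(p),\beta}\,c^{\lambda_{A''}(p)}_{\beta,\nu(p)}\neq0$ for all $p$;
\item $a_l\leq e_{i_l}$ and $e_{j_l}\leq b_l$ for all $l$, and $|e|=|a|+|b|+|q|$;
\item for every non-empty set $S$ of indices of $a$,
$$\sum_{l\in S}(e_{i_l}-a_l)\leq q_{[\#S]}+\sum_{l\,:\,j_l<i_{\max S}}(b_l-e_{j_l}).$$
\end{enumerate}
\end{corollary}

\begin{proof}
All strands have level $4$ or $5$, so $\nu^2=\nu^3=0$; put $\nu=\nu^4$. A linkage without crossing pairs is a splitting of $[n]$ as above. As in the proof of Theorem \ref{Thm:ineq}, the inequalities \eqref{Eq:ineq} imply $x(\Sigma_4)-|q|=x(\Sigma_5)$, which is the equality in (2). Given this equality, the right hand side of \eqref{Eq:ineq} is $x(\Sigma_5)$. Since $x\geq0$, it suffices to test the largest independent set with a given part $S$ in level $4$. This gives (3).
\end{proof}

\subsection{Polynomial matrices}
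A matrix of binary forms whose $(i,j)$ entry has degree $b_i-a_j$, or is zero, is a map $\cO(a)\to\cO(b)$. Its kernel and cokernel record its minimal indices and elementary divisors. When all entries have the same degree, the possible invariants were found by De Ter\'an, Dopico and Van Dooren \cite{DDV} for infinite fields. We obtain the answer for arbitrary row and column degrees.

\begin{corollary}
Let $\cT$ be a torsion sheaf of type $\nu$. There is a map $\cO(a)\to\cO(b)$ with kernel $\cO(\kappa)$ and cokernel $\cO(r)\oplus\cT$ if and only if the pair $\big((\kappa,a,b,r),(0,\nu,0)\big)$ is admissible.
\end{corollary}

\begin{proof}
Such a map exists exactly when there is a complex $\cO(\kappa)\to\cO(a)\to\cO(b)\to\cO(r)$ whose only cohomology is $\cT$, placed at $\cO(b)$. Apply Theorem \ref{Thm:global}.
\end{proof}

\subsection{Complexity}

\begin{corollary}
Given three pencils over $\mathbb{Q}$ in Kronecker form, together with their elementary divisors, it is NP-complete to decide whether $A$ is an extension of $A''$ by $A'$.
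\end{corollary}

\begin{proof}
Theorem \ref{Thm:Carlson} gives a certificate. It consists of the partitions, Littlewood--Richardson tableaux for (1), a linkage, the vectors $w^{k,p}$, and an expression of $z$ in the generators of $C_\Sigma$. The last item is a non-negative integer solution of a linear system of polynomial size, so it can be chosen of polynomial size \cite[Chapter 17]{Sch}.

For hardness we use the strongly NP-complete problem 3-Partition \cite{GJ}. One is given integers $d_1,\ldots,d_{3m}$ with $D/4<d_l<D/2$ and sum $mD$, and asks whether they split into $m$ groups of sum $D$. Let $\ell_l$ be the $l$-th prime. The forms $g_l=\xi^{d_l}-\ell_l\eta^{d_l}$ are irreducible and pairwise coprime. Let $A''$ be regular with elementary divisors $g_1,\ldots,g_{3m}$. Let $A'$ and $A$ have only row minimal indices, equal to
$$a_i=(m-i)(D+1),\qquad e_i=a_i+D\qquad(1\leq i\leq m).$$
By Lemma \ref{Lem:snake}, an extension exists if and only if some map $\cO(a)\to\cO(e)$ has determinant $g_1\cdots g_{3m}$. Every such map is triangular, because $e_i<a_j$ for $i>j$. Its diagonal entries have degree $D$, so they split the $g_l$ into $m$ groups of total degree $D$. Conversely, such a splitting gives a diagonal map with this determinant.
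\end{proof}

\begin{thebibliography}{99}

\bibitem{BZ}
I.~Baraga\~na, I.~Zaballa,
\emph{Feedback invariants of restrictions and quotients: series connected systems}, Linear Algebra Appl. 351/352 (2002), 69--89.

\bibitem{Ba}
S.~Barannikov,
\emph{The framed Morse complex and its invariants}, Adv. Soviet Math. 21 (1994), 93--115.

\bibitem{BK}
P.~Baumann, C.~Kassel,
\emph{The Hall algebra of the category of coherent sheaves on the projective line}, J. Reine Angew. Math. 533 (2001), 207--233.

\bibitem{Be}
A.~Beilinson,
\emph{Coherent sheaves on $\mathbb{P}^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978), 214--216.

\bibitem{Ca}
D.~Carlson,
\emph{Inequalities relating the degrees of elementary divisors within a matrix}, Simon Stevin 44 (1970), 3--10.

\bibitem{DDV}
F.~De Ter\'an, F.~M.~Dopico, P.~Van Dooren,
\emph{Matrix polynomials with completely prescribed eigenstructure}, SIAM J. Matrix Anal. Appl. 36 (2015), 302--328.

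\bibitem{DS}
M.~Dodig, M.~Sto\v{s}i\'c,
\emph{The general matrix pencil completion problem: a minimal case}, SIAM J. Matrix Anal. Appl. 40 (2019), 347--369.

\bibitem{FF}
L.~R.~Ford, D.~R.~Fulkerson,
\emph{Flows in networks}, Princeton University Press, 1962.

\bibitem{Fu}
W.~Fulton,
\emph{Eigenvalues, invariant factors, highest weights, and Schubert calculus}, Bull. Amer. Math. Soc. 37 (2000), 209--249.

\bibitem{Ga}
F.~R.~Gantmacher,
\emph{The theory of matrices}, Vol. 2, Chelsea, New York, 1959.

\bibitem{GJ}
M.~R.~Garey, D.~S.~Johnson,
\emph{Computers and intractability}, Freeman, San Francisco, 1979.

\bibitem{Ka}
J.~Kamnitzer,
\emph{Mirkovi\'c--Vilonen cycles and polytopes}, Ann. of Math. 171 (2010), 245--294.

\bibitem{Kl}
T.~Klein,
\emph{The multiplication of Schur-functions and extensions of $p$-modules}, J. London Math. Soc. 43 (1968), 280--284.

\bibitem{LMZZ}
J.~J.~Loiseau, S.~Mondi\'e, I.~Zaballa, P.~Zagalak,
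\emph{Assigning the Kronecker invariants of a matrix pencil by row or column completions}, Linear Algebra Appl. 278 (1998), 327--336.

\bibitem{Ro}
H.~H.~Rosenbrock,
\emph{State-space and multivariable theory}, Nelson, London, 1970.

\bibitem{Sc}
E.~Schlesinger,
\emph{Extensions of vector bundles on $\mathbb{P}^1$}, Comm. Algebra 28 (2000), 5883--5889.

\bibitem{Sch}
A.~Schrijver,
\emph{Theory of linear and integer programming}, Wiley, Chichester, 1986.

\bibitem{Sz}
C.~Sz\'ant\'o,
\emph{Hall numbers and the composition algebra of the Kronecker algebra}, Algebr. Represent. Theory 9 (2006), 465--495.

\bibitem{SS}
C.~Sz\'ant\'o, I.~Sz\"oll\H{o}si,
\emph{On preprojective short exact sequences in the Kronecker case}, J. Pure Appl. Algebra 216 (2012), 1171--1177.

\end{thebibliography}
\end{document}
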